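\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Op}{\mathcal{O}_p}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Sobolev extension is inherited by higher orders exactly when $kp\geq n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe how the Sobolev extension property depends on the order of smoothness. Let $1<p\leq\infty$ and let $\Omega\subset\R^n$ be a $W^{k,p}$-extension domain. If $kp\geq n$, then $\Omega$ is a $W^{l,p}$-extension domain for every $l>k$. If $kp<n<(k+1)p$, this happens precisely when $\Omega$ is locally of bounded turning. Conversely, we show that there are no other implications between two orders. Unless $n/p\in\{2,3,\dots\}$, we determine all the sets that occur as the set of extension orders of a domain in $\R^n$.
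\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq2$, be a domain, let $k\in\N=\{1,2,\dots\}$ and let $1<p\leq\infty$. We write $\nabla^ju$ for the array of distributional derivatives of $u$ of order $j$. The Sobolev space $W^{k,p}(\Omega)$ consists of the functions with finite norm
\[
\|u\|_{W^{k,p}(\Omega)}:=\sum_{j=0}^k\|\nabla^ju\|_{L^p(\Omega)}.
\]
We call $\Omega$ a $W^{k,p}$-extension domain if each $u\in W^{k,p}(\Omega)$ is the restriction of some $U\in W^{k,p}(\R^n)$. By the open mapping theorem, one can then choose $U$ with $\|U\|_{W^{k,p}(\R^n)}\leq C\|u\|_{W^{k,p}(\Omega)}$. This paper is about the set of extension orders
\[
\Op(\Omega):=\{k\in\N:\ \Omega\ \text{is a $W^{k,p}$-extension domain}\}.
\]
It equals $\N$ for Lipschitz domains by the theorem of Calder\'on and Stein \cite{Stein}, and for $(\epsilon,\delta)$-domains by the theorem of Jones \cite{Jones}. It is empty for a slit disk.

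The comparison of different orders goes back to Whitney \cite{Whitney}, whose theorem on quasiconvex domains shows that $1\in\mathcal O_\infty(\Omega)$ implies $\mathcal O_\infty(\Omega)=\N$; see \cite[Theorem 7]{HKT}. Zobin \cite{Zobin} disproved the converse: for each $k\geq2$ there is a planar $W^{k,\infty}$-extension domain for which all lower orders fail. For $n<p<\infty$, Shvartsman \cite{Shvar2} gave a condition that suffices for all orders, and Gong, Haj\l asz, Koskela and Zhong announced in \cite{Gong} that order one implies all the others; see also \cite{Koskela}. Shvartsman and Zobin \cite{SZ} proved that the order plays no role for bounded simply connected planar domains when $p>2$. The question is also met in the work of Koskela and Zhu \cite{KZ} on products of first order extension domains. A direct higher order version of their slicewise estimates would have to handle mixed derivatives, and for these one would like to have the lower orders available.

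Our main result concerns arbitrary domains and arbitrary orders.

\begin{thm}\label{main}
Let $n\geq2$ and $1<p\leq\infty$. If $S=\Op(\Omega)$ for a domain $\Omega\subset\R^n$, then the following hold for every $k\in S$.

$(A)$ If $kp\geq n$, then $S$ contains every $l>k$.

$(B)$ If $kp<n<(k+1)p$, then $S$ contains either every $l>k$ or no $l>k$.

\noindent Conversely, if $n/p\notin\{2,3,\dots\}$, then every set $S\subset\N$ with these two properties equals $\Op(\Omega)$ for some bounded domain $\Omega\subset\R^n$. For the remaining exponents the same is true, provided that the conclusion of $(B)$ also holds when $k\in S$ and $(k+1)p=n$.
\end{thm}

For example, in the plane the possible sets are the empty set, the half-lines $\{k,k+1,\dots\}$ and, when $p<2$, the set $\{1\}$. The following consequences have no exceptional exponents.

\begin{cor}\label{pairs}
$(1)$ Let $n\geq2$, $1<p\leq\infty$ and $k\neq l$. Every $W^{k,p}$-extension domain in $\R^n$ is a $W^{l,p}$-extension domain if and only if $l>k$ and $kp\geq n$.

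$(2)$ Let $1<p<\infty$. A set $S\subset\N$ equals $\Op(\Omega)$ for a domain $\Omega$ in some $\R^n$ if and only if $S$ or $\N\setminus S$ is finite.
\end{cor}

The alternative in $(B)$ is decided by a simple geometric condition. We say that $\Omega$ is \emph{locally of bounded turning} if there are $\lambda\geq1$ and $r_0>0$ such that any $x,y\in\Omega$ with $0<|x-y|<r_0$ can be joined by a curve in $\Omega\cap B(x,\lambda|x-y|)$. Nothing is required of the length of the curve. Theorem \ref{ascent} below says that the higher orders are present exactly when this condition holds.

To pass from order $k$ to order $k+1$, we first extend the gradient of $u$. On each ball this gives a polynomial $P$ such that all derivatives of $u-P$ are small, and the problem is to control the oscillation of $u-P$ itself. We cannot use a first order Poincar\'e inequality on $\Omega$, since $\Omega$ need not be a $W^{1,p}$-extension domain. Instead we apply the extension property to nonlinear functions of $u-P$. An iteration in the style of De Giorgi \cite{DG}, related to the measure density argument of \cite{HKT}, shows that the values of $u-P$ form a bounded number of clusters. Bounded turning then bounds the oscillation, and a trace theorem of Shvartsman \cite{Shvar} finishes the proof.

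The converse uses two constructions. One gives a set that is removable for $W^{k,p}$ but not for $W^{k-1,p}$, and so carries Zobin's phenomenon over to all exponents. The other uses wedges that nearly touch, a device familiar from first order examples \cite{Mazya,Romanov}. We link the wedges in a cycle by small hinges. The cycle can move exactly when certain powers $(t-h_i)^s$ are linearly dependent, and this lets us prescribe the orders that fail.

We do not treat $p=1$. When $n/p\in\{2,3,\dots\}$, Theorem \ref{main} leaves undecided those infinite sets with property $(A)$ that contain $n/p-1$ but not $n/p$.

\section{Preliminaries}

\subsection{Notation and known results}

The letter $C$ denotes a positive constant whose value may vary. We write $B$ for the open unit ball of $\R^n$, $B^c(x,r)$ for a ball in $\R^c$, and $\mathcal M$ for the Hardy--Littlewood maximal operator. The Taylor polynomial of degree $j$ of $u$ at $x$ is
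\[
T^j_xu(y):=\sum_{|\alpha|\leq j}D^\alpha u(x)\frac{(y-x)^\alpha}{\alpha!}.
\]

The first result we need is due to Haj\l asz, Koskela and Tuominen \cite[Theorem 2]{HKT}.

\begin{thm}\label{hkt}
If $p<\infty$ and $\Op(\Omega)\neq\emptyset$, then
\begin{equation}\label{density}
|\Omega\cap B(x,r)|\geq r^n/C\qquad\text{for all } x\in\Omega,\ 0<r\leq1.
\end{equation}
\end{thm}

The next one is Shvartsman's trace theorem \cite{Shvar}.

\begin{thm}\label{trace}
Let $\Omega$ satisfy \eqref{density}, and let $1<p<\infty$ and $l\in\N$. A function $u\in L^p(\Omega)$ has an extension in $W^{l,p}(\R^n)$ if and only if
\[
u^\#_l(x):=\sup_{r>0}\ \inf_{\deg P<l}\ r^{-l-n}\int_{\Omega\cap B(x,r)}|u-P|\,dy
\]
belongs to $L^p(\Omega)$.
\end{thm}

For $p=\infty$ we use Whitney's extension theorem in the following form, see \cite[Chapter VI, \S2]{Stein}.

\begin{thm}\label{whitney}
Let $u\in C^k(\Omega)$ have bounded derivatives of orders $0,\dots,k$, and suppose that
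\begin{equation}\label{jet}
|D^\alpha(u-T_x^ku)(y)|\leq C|x-y|^{k+1-|\alpha|}\qquad\text{for all } x,y\in\Omega
\end{equation}
whenever $|\alpha|\leq k$. Then $u$ has an extension in $W^{k+1,\infty}(\R^n)$.
\end{thm}

By Stein's theorem \cite[Chapter VI, \S3]{Stein}, an open set with uniformly Lipschitz boundary has an extension operator that is bounded on every $W^{k,p}$. Its norm depends only on $n,k,p$ and the Lipschitz character of the set.

We also use three standard inequalities. If $E\subset B$ has positive measure, then the Poincar\'e inequality and the Brudnyi--Ganzburg inequality for polynomials \cite{BG} give
\begin{equation}\label{poincare}
\|U\|_{W^{k,p}(B)}\leq C\big(\|\nabla^kU\|_{L^p(B)}+\|U\|_{L^p(E)}\big),
\end{equation}
where $C$ depends on $E$ only through a lower bound for $|E|$. The other two follow from the one-dimensional Hardy inequalities on rays, see \cite{Mazya}. Let $m\in\N$ and $p<\infty$. If $mp<c$ and $f\in W^{m,p}(\R^c)$, then
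\begin{equation}\label{hardy1}
\big\||y|^{-m}f\big\|_{L^p(\R^c)}\leq C\|\nabla^mf\|_{L^p(\R^c)}.
\end{equation}
If $mp>c$, $0<\epsilon<1/4$ and $f\in W^{1,p}(\R^c)$, then
\begin{equation}\label{hardy2}
\big\||y|^{-m}f\big\|_{L^p(\epsilon<|y|<1)}\leq C\big\||y|^{1-m}\nabla f\big\|_{L^p(\epsilon<|y|<1)}+C\epsilon^{-m}\|f\|_{L^p(|y|<2\epsilon)}.
\end{equation}

\subsection{Rescaled domains}

For $x\in\Omega$ and $0<r\leq1$ we put $\Omega_{x,r}:=r^{-1}(\Omega-x)$.

\begin{lem}\label{scale}
Let $k\in\Op(\Omega)$. For every $w\in W^{k,p}(\Omega_{x,r})$ there is $W\in W^{k,p}(B)$ with $W=w$ on $B\cap\Omega_{x,r}$ and
\[
\|W\|_{W^{k,p}(B)}\leq C\|w\|_{W^{k,p}(\Omega_{x,r})},
\]
where $C$ is independent of $x$, $r$ and $w$.
\end{lem}

\begin{proof}
Assume that $w$ has norm one. The norm of $w((\cdot-x)/r)$ in $W^{k,p}(\Omega)$ is at most $r^{n/p-k}$. Extending this function and scaling back, we obtain an extension $W$ of $w$ with $\|\nabla^kW\|_{L^p(\R^n)}\leq C$. For $p<\infty$, the lower order derivatives are controlled on $B$ by \eqref{density} and \eqref{poincare}. For $p=\infty$, they are controlled by Taylor's formula at $0\in\Omega_{x,r}$.
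\end{proof}

The next lemma is the usual capacity argument from the first order theory.

\begin{lem}\label{turning}
If $l\in\Op(\Omega)$ and $lp\geq n$, then $\Omega$ is locally of bounded turning.
\end{lem}

\begin{proof}
Let $\lambda>2$, $x,y\in\Omega$ and $0<r:=\lambda|x-y|\leq1$. Suppose that $x$ and $y$ lie in different components of $\Omega\cap B(x,r)$. It suffices to bound $\lambda$.

Let $G_0$ and $G_1$ be the corresponding components of $B\cap\Omega_{x,r}$. Since $\Omega$ is connected, both meet every sphere $\partial B(0,t)$ with $1/\lambda<t<1$. Fix $\phi\in C_c^\infty(B)$ with $\phi=1$ on $\frac12B$, and apply Lemma \ref{scale} to $w=\phi\chi_{G_0}$. As $lp\geq n$, the Sobolev embedding gives $\|\nabla W\|_{L^n(B)}\leq C$. For almost every $t\in(1/\lambda,1/2)$, the function $W$ takes both values $0$ and $1$ on open subsets of $\partial B(0,t)$. Morrey's inequality on this sphere yields $\int_{\partial B(0,t)}|\nabla W|^n\geq1/(Ct)$. Integration in $t$ gives $\log(\lambda/2)\leq C$.
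\end{proof}

\section{Proof of the first part of Theorem \ref{main}}

Both $(A)$ and $(B)$ are contained in the following result.

\begin{thm}\label{ascent}
Let $1<p\leq\infty$ and $(k+1)p>n$, and let $\Omega\subset\R^n$ be a $W^{k,p}$-extension domain. Then the following conditions are equivalent:

$(a)$ $\Omega$ is a $W^{l,p}$-extension domain for some $l>k$;

$(b)$ $\Omega$ is a $W^{l,p}$-extension domain for every $l>k$;

$(c)$ $\Omega$ is locally of bounded turning.

\noindent If $kp\geq n$, then all three hold.
\end{thm}

\begin{proof}
Clearly $(b)$ implies $(a)$. By Lemma \ref{turning}, $(c)$ follows from $(a)$, and also from $kp\geq n$. By induction on $k$, it remains to show that $(c)$ implies $k+1\in\Op(\Omega)$. Steps 1 and 2 treat $p<\infty$, and Step 3 treats $p=\infty$.

For $i\geq0$ put $t_i:=\frac12+2^{-i-1}$. Choose $\psi_i\in C_c^\infty(-t_i,t_i)$ with $\psi_i=1$ on $[-t_{i+1},t_{i+1}]$ and $|\psi_i^{(j)}|\leq C2^{ij}$ for $0\leq j\leq k$.

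\textbf{Step 1}: Let $p<\infty$, and fix $q\in(1,p)$ so that
\[
\sigma:=(k+1)q>\max\{n,kp\}.
\]
Let $\Omega'$ be any of the domains $\Omega_{x,r}$. Suppose that $v\in W^{k+1,p}(B\cap\Omega')$ is continuous and that $\nabla v$ is the restriction of a vector field $H$ with $\|H\|_{W^{k,q}(B)}\leq1$. We prove that
\begin{equation}\label{osc}
\sup_\Gamma v-\inf_\Gamma v\leq C\qquad\text{for every connected set }\Gamma\subset\tfrac12B\cap\Omega',
\end{equation}
with $C$ independent of $\Omega'$ and $v$.

For $1\leq j\leq k$ we have
\[
\frac1q-\frac j\sigma=\frac{k+1-j}{\sigma}<\frac{k+1-j}{n},
\]
so $\nabla^{j-1}H\in W^{k+1-j,q}(B)\subset L^{\sigma/j}(B)$. Hence
\[
g:=1+\sum_{j=1}^k|\nabla^jv|^{k/j}\qquad\text{satisfies}\qquad\|g\|_{L^{\sigma/k}(B\cap\Omega')}\leq C.
\]
Put $\theta:=1/p-k/\sigma$. By the choice of $\sigma$ there is $\tau\in(p,\infty)$ with
\[
\max\{0,1/p-k/n\}<1/\tau<\theta.
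\]

Fix $y_0\in\frac12B\cap\Omega'$ and define
\[
E_i:=\{y\in\Omega':|y|<t_i,\ |v(y)-v(y_0)|<t_i\},\qquad w_i(y):=\psi_i(|y|)\,\psi_i(v(y)-v(y_0)),
\]
with $w_i=0$ on $\Omega'\setminus B$. Then $w_i=1$ on $E_{i+1}$. By the chain rule, which is justified by local mollification of $v$, each derivative of $w_i$ of order at most $k$ is bounded by a sum of terms
\[
C2^{ik}\chi_{E_i}|\nabla^{j_1}v|\cdots|\nabla^{j_m}v|,\qquad j_1+\dots+j_m\leq k,
\]
where $m\geq0$ and each index is positive. Since $|\nabla^jv|\leq g^{j/k}$ and $g\geq1$, each term is at most $C2^{ik}g\chi_{E_i}$. Lemma \ref{scale}, the embedding $W^{k,p}(B)\subset L^\tau(B)$ and H\"older's inequality give
\[
|E_{i+1}|^{1/\tau}\leq C\|w_i\|_{W^{k,p}(\Omega')}\leq C2^{ik}\|g\|_{L^p(E_i)}\leq C2^{ik}|E_i|^\theta.
\]
Thus $|E_{i+1}|\leq C_0^{i+1}|E_i|^\beta$, where $\beta:=\tau\theta>1$ and $C_0\geq2$. If $|E_0|\leq\gamma:=C_0^{-\beta/(\beta-1)^2}$, then induction gives $|E_i|\leq C_0^{-i/(\beta-1)}|E_0|\to0$. This is impossible, because by the continuity of $v$ all the sets $E_i$ contain a common neighborhood of $y_0$. Therefore
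\[
\big|\{y\in B\cap\Omega':|v(y)-v(y_0)|<1\}\big|\geq\gamma\qquad\text{for every } y_0\in\tfrac12B\cap\Omega'.
\]
Values $v(y_0)$ at mutual distance at least $2$ give disjoint sets here, so $v(\frac12B\cap\Omega')$ contains at most $|B|/\gamma$ such values. Since $v(\Gamma)$ is an interval, \eqref{osc} follows.

\textbf{Step 2}: Let $p<\infty$ and $u\in W^{k+1,p}(\Omega)$. We show that $u$ has an extension. As $(k+1)p>n$, we may take $u$ continuous in $\Omega$. Extend $\nabla u$ componentwise to $V\in W^{k,p}(\R^n;\R^n)$ and set
\[
F:=\big(\mathcal M(|\nabla^kV|^q)\big)^{1/q}.
\]
Since $q<p$, we have $F\in L^p(\R^n)$.

Let $x\in\Omega$ with $F(x)<\infty$, and let $0<r\leq\min\{1,r_0\}$, where $r_0$ and $\lambda$ are the constants in $(c)$. Let $P$ be the polynomial of degree at most $k$ for which $D^\alpha(u-P)$ has mean zero on $\Omega\cap B(x,r)$ whenever $|\alpha|\leq k$. Then all derivatives of $V-\nabla P$ of order less than $k$ have mean zero on this set. By \eqref{density} and repeated use of the Poincar\'e inequality on $B(x,r)$,
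\[
\|\nabla^j(V-\nabla P)\|_{L^q(B(x,r))}\leq Cr^{k-j+n/q}F(x),\qquad0\leq j\leq k.
\]
Hence Step 1 applies to $v(y)=(u-P)(x+ry)/(C\mu r^{k+1})$ for any $\mu>F(x)$. Every $y\in\Omega\cap B(x,r/(2\lambda))$ can be joined to $x$ in $\Omega\cap B(x,r/2)$, so \eqref{osc} gives
\[
|(u-P)(y)-(u-P)(x)|\leq Cr^{k+1}F(x)\qquad\text{for } y\in\Omega\cap B(x,r/(2\lambda)).
\]
This controls the small radii in the definition of $u^\#_{k+1}(x)$. For the other radii we take the zero polynomial. Altogether,
\[
u^\#_{k+1}\leq CF+C\mathcal M(u\chi_\Omega)\in L^p(\Omega).
\]
By Theorems \ref{hkt} and \ref{trace}, $u$ has an extension in $W^{k+1,p}(\R^n)$.

\textbf{Step 3}: Let $p=\infty$ and $\|u\|_{W^{k+1,\infty}(\Omega)}\leq1$. Since $\nabla u$ extends to $W^{k,\infty}(\R^n;\R^n)$, Taylor's formula gives \eqref{jet} for $1\leq|\alpha|\leq k$. By Theorem \ref{whitney}, only the case $\alpha=0$ remains.

For $x\in\Omega$ and $0<r\leq1$, put $v(z):=r^{-k-1}(u-T_x^ku)(x+rz)$. Then $v(0)=0$, and the derivatives of $v$ of orders $1,\dots,k$ are bounded by $C$ on $B\cap\Omega_{x,r}$. Hence $w(z):=\psi_0(|z|)\psi_0(v(z))$ has norm at most $C$ in $W^{k,\infty}(\Omega_{x,r})$. By Lemma \ref{scale}, $w$ is $C_1$-Lipschitz on $B\cap\Omega_{x,r}$, where $C_1\geq1$ is independent of $x$ and $r$. Since $w(0)=1$, we have $w(z)\neq0$, and thus $|v(z)|<1$, for all $z\in\Omega_{x,r}$ with $|z|<1/C_1$. The choice $r=2C_1|x-y|$ gives \eqref{jet} for $\alpha=0$ when $|x-y|\leq1/(2C_1)$. For larger distances the estimate follows from the boundedness of $u$ and its derivatives.
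\end{proof}

\section{Proof of the second part of Theorem \ref{main}}

A \emph{gap} of $S\subset\N$ is a maximal interval $[a,b]$ of consecutive integers in $\N\setminus S$, where $b=\infty$ is allowed. We produce each gap separately and then combine the results.

\subsection{Blocks}

Let $Q:=(-1,1)^n$. A \emph{block} is a domain $G\subset Q$ that contains $Q\cap\{|x_1|>1/2\}$.

\begin{defn}
A sequence of blocks $(G_m)$ is good for the order $k$ if every $u\in W^{k,p}(G_m)$ has an extension $U\in W^{k,p}(Q)$ with
\[
\|\nabla^kU\|_{L^p(Q)}\leq C\|\nabla^ku\|_{L^p(G_m)},
\]
where $C$ is independent of $m$ and $u$. It is bad for the order $k$ if there are $u_m\in W^{k,p}(G_m)$ with bounded norms, vanishing for $|x_1|>1/2$, such that
\[
\inf\big\{\|\nabla^kU\|_{L^p(Q)}:U\in W^{k,p}(Q),\ U|_{G_m}=u_m\big\}\to\infty.
\]
Here $\inf\emptyset=\infty$.
\end{defn}

\begin{lem}\label{glue}
Given finitely many sequences of blocks, there is a bounded domain $\Omega$ such that $k\in\Op(\Omega)$ if all the sequences are good for $k$, and $k\notin\Op(\Omega)$ if one of them is bad for $k$.
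\end{lem}

\begin{proof}
List all the blocks as $G_1,G_2,\dots$. On the outside of the face $\{x_1=1\}$ of $Q$, place homothetic copies $Q_i$ of $Q$, with ratios $r_i\leq1$, each having one face in that face of $Q$. Choose them so that the cubes $3Q_i$ are pairwise disjoint and meet no other face of $Q$. Let $D$ be the union of $Q$, the cubes $Q_i$ and the open faces along which they are attached. We obtain $\Omega$ from $D$ by replacing each $Q_i$ with the corresponding copy of $G_i$.

Suppose that all the sequences are good for $k$, and let $u\in W^{k,p}(\Omega)$. Extend $u$ inside each $Q_i$ to get a function $\tilde u$ on $D$ with $\nabla^k\tilde u\in L^p(D)$. Let $U_0\in W^{k,p}(\R^n)$ extend $u|_Q$. Then $w:=\tilde u-U_0$ vanishes on $Q$. The sets $D\cap3Q_i$ are mutually similar Lipschitz domains. The Poincar\'e inequality, Stein's theorem and a cutoff give extensions $W_i$ of $w|_{D\cap3Q_i}$, supported in $2Q_i$, with
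\[
\|W_i\|_{W^{k,p}(\R^n)}\leq C\|\nabla^kw\|_{L^p(Q_i)}.
\]
Hence $U_0+\sum_iW_i\in W^{k,p}(\R^n)$ extends $u$.

If a sequence is bad for $k$, transplant its functions to the corresponding cubes $Q_i$ and let them be zero in the rest of $\Omega$. Their norms are at most $Cr_i^{n/p-k}$, while the least norm of an extension, divided by $r_i^{n/p-k}$, is unbounded. So $k\notin\Op(\Omega)$.
\end{proof}

\subsection{Gaps that begin at order one}

In the next construction we integrate the derivative of a Taylor polynomial along curves, as Whitney did in \cite{Whitney}. We also use the principle that the values of a smooth function on a non-flat set determine its derivatives there, see \cite{JW}.

\begin{prop}\label{removable}
Let $k\geq2$ and $1<p\leq\infty$. There is a compact set $K\subset[-\frac12,\frac12]^2$ of measure zero and with connected complement such that

$(1)$ every $f\in W^{k,p}(\R^2\setminus K)$ belongs to $W^{k,p}(\R^2)$;

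$(2)$ some $u\in W^{k-1,p}(\R^2\setminus K)$ that vanishes outside $[-\frac12,\frac12]^2$ does not belong to $W^{1,1}(\R^2)$.
\end{prop}

\begin{proof}
By a \emph{wall} we mean a finite union of closed segments that are parallel to the axes and have rational endpoints. Notice that $k>2/p$.

\textbf{Step 1}: We modify the edge $e=[0,1]\times\{0\}$ into a wall $\Gamma_\delta$, called a gate.

Fix $k$ disjoint closed rectangles in $(\frac14,\frac34)\times[0,\frac15)$ that stand on $e$ and have rational vertices and different heights. We call them towers. Fix $k$ rational points in the interior of the top side of each tower, and let $\Sigma$ be the set of these $k^2$ points. A polynomial of degree less than $k$ that vanishes on $\Sigma$ vanishes on $k$ parallel lines, and hence identically. So $\max_\Sigma|P|$ is a norm on these polynomials.

Let $\delta>0$ be small and rational, and let $N$ be an odd integer with
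\begin{equation}\label{N}
1\leq N\delta^{k-2/p}\leq2.
\end{equation}
For $z\in\Sigma$, divide the square $L_z:=z+[0,\delta]^2$ by vertical segments into $N$ corridors of width $h:=\delta/N$, numbered from left to right. The following open segments are called doors: the bottom of the first corridor (the entrance); the top of the last corridor (the exit); and the upper quarter, for odd $i$, or the lower quarter, for even $i$, of the segment between corridors $i$ and $i+1$.

The gate $\Gamma_\delta$ is the union of $e$ and the boundaries of all towers and corridors, with the doors and the open bases of the towers removed. Thus one crosses the gate from below by entering a tower and then running through all the corridors of some $L_z$.

\textbf{Step 2}: We show that the gate ties its two sides together at order $k$. Let $X_0:=[\frac14,\frac34]\times[-\frac34,\frac34]$, let $B^\pm$ be the disks of radius $\frac18$ centered at $(\frac12,\pm\frac12)$, and put
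\[
P^\pm(z):=\frac1{|B^\pm|}\int_{B^\pm}T_x^{k-1}f(z)\,dx.
\]
We claim that there is a compact set $X\subset X_0\setminus\Gamma_\delta$, containing $B^\pm$, such that
\begin{equation}\label{gate}
\max_\Sigma|P^+-P^-|\leq C\|\nabla^kf\|_{L^p(X)}
\end{equation}
for every $f$ of class $W^{k,p}$ near $X$, with $C$ independent of $\delta$.

Fix $z\in\Sigma$ and let $v(x):=T_x^{k-1}f(z)$. When $v$ is differentiated, all terms but those of the highest order cancel, so
\[
|\nabla v(x)|\leq C|x-z|^{k-1}|\nabla^kf(x)|.
\]
We move a closed disk $\Delta(s)\subset X_0\setminus\Gamma_\delta$ from $\overline{B^-}$ to $\overline{B^+}$ through $L_z$, with center and radius $1$-Lipschitz in $s$. Let $X$ be the union of all these disks, for all $z\in\Sigma$. Differentiating the mean of $v$ over $\Delta(s)$, we get
\begin{equation}\label{moving}
|P^+(z)-P^-(z)|\leq2\int\frac1{|\Delta(s)|}\int_{\Delta(s)}|\nabla v|\,dx\,ds.
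\end{equation}
We now describe the motion and estimate the right-hand side, assuming that $\|\nabla^kf\|_{L^p(X)}\leq1$.

Inside $L_z$ the radius is $h/4$, and the center runs at unit speed along the midlines of the corridors and through the midpoints of the doors. A given point is covered for a set of times of measure at most $Ch$. So this part contributes at most
\[
Ch^{-1}\int_{X\cap B(z,2\delta)}|\nabla v|\,dx\leq Ch^{-1}\delta^{k-1}\delta^{2-2/p}=CN\delta^{k-2/p}\leq C.
\]
Below the entrance and above the exit, the center moves vertically at unit speed, and the radius is $\max\{h,s\}/4$ at distance $s\in[0,s_0]$ from the door. Here $s_0>0$ is small and depends only on the towers and $\Sigma$. By H\"older's inequality on each disk, these parts contribute at most
\begin{align*}
C\int_0^{s_0}(\delta+s)^{k-1}(h+s)^{-2/p}ds
&\leq C\delta^{k-1}h^{-1/p}\int_0^\delta s^{-1/p}ds+C\int_0^{s_0}s^{k-1-2/p}ds\\
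&\leq CN^{1/p}\delta^{k-2/p}+C\leq C.
\end{align*}
The remaining motion, from $\overline{B^-}$ into the tower and from above the exit to $\overline{B^+}$, can be made in bounded time with radius at least $s_0/4$. It also contributes at most $C$. This proves \eqref{gate}.

If there is no wall in $X_0$, then \eqref{gate} holds with $X=X_0$, as one sees by moving the disk straight up.

\textbf{Step 3}: We show that the gate is cheap to cross at lower orders. Fix a smooth $\psi:\R\to[0,1]$ with $\psi=0$ on $(-\infty,\frac13]$ and $\psi=1$ on $[\frac23,\infty)$. In the $i$-th corridor of $L_z$, write $t=(x_2-z_2)/\delta$ and set
\[
\vartheta:=\frac{i-1+\psi(t)}N\quad\text{for odd }i,\qquad\vartheta:=\frac{i-\psi(t)}N\quad\text{for even }i.
\]
This function is smooth across the doors, takes values in $[0,1]$, and equals $0$ near the entrance and $1$ near the exit. By \eqref{N},
\begin{equation}\label{cheap}
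\|\nabla^j\vartheta\|_{L^p(L_z\setminus\Gamma_\delta)}\leq CN^{-1}\delta^{2/p-j}\leq C\delta,\qquad1\leq j\leq k-1.
\end{equation}

\textbf{Step 4}: We construct walls $K_i$, increasing domains $\Omega_i$ with $\dist(\Omega_i,K_i)>0$, and functions $u_i\in C^\infty(\R^2\setminus K_i)$ with bounded derivatives of every order. Let $K_0$ and $u_0$ be the boundary and the characteristic function of $[-\frac14,\frac14]^2$, and let $\Omega_0:=\R^2\setminus[-\frac12,\frac12]^2$.

Suppose that stage $i-1$ is complete. The wall $K_{i-1}$ is a union of edges of a grid $\epsilon\mathbb Z^2$ with $\epsilon$ rational. For each open square of this grid adjacent to the wall, extend the restriction of $u_{i-1}$ to a smooth function on $\R^2$ with bounded derivatives. Let $\epsilon_i:=\epsilon/m$, where the integer $m$ is large; in particular,
\[
\epsilon_i<\min\{2^{-i-3},\dist(\Omega_{i-1},K_{i-1})\}.
\]
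We obtain $K_i$ by replacing each edge of $\epsilon_i\mathbb Z^2$ that lies in $K_{i-1}$ with a similar copy of $\Gamma_\delta$. Towers and corridors that belong to different edges are disjoint.

For each such edge, let $u^+$ be the chosen extension of $u_{i-1}$ from the side on which the towers stand, and $u^-$ the one from the other side. Set $u_i:=u^-$ in the towers, $u_i:=(1-\vartheta)u^-+\vartheta u^+$ in the corridors, and $u_i:=u_{i-1}$ elsewhere. These definitions match smoothly across the bases of the towers and the doors, and $u_i=u_{i-1}$ on $\Omega_{i-1}$.

Let $0\leq j\leq k-1$, and let $C'$ denote constants that depend only on stage $i-1$ and the chosen extensions. The modified set has area at most $C'\epsilon_i$. On it, $\nabla^ju_i$ is a convex combination of $\nabla^ju^-$ and $\nabla^ju^+$, plus terms that contain derivatives of $\vartheta$. The convex combination is bounded by $\|\nabla^ju_{i-1}\|_{L^\infty}+C'\epsilon_i$. For fixed $\epsilon_i$, the other terms tend to zero in $L^p$ as $\delta\to0$, by \eqref{cheap}. Choosing first $\epsilon_i$ and then $\delta$ small, we obtain, both for finite and for infinite $p$,
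\begin{equation}\label{increment}
\|\nabla^ju_i\|_{L^p(\R^2\setminus K_i)}\leq\|\nabla^ju_{i-1}\|_{L^p(\R^2\setminus K_{i-1})}+2^{-i-3}.
\end{equation}

To each edge of $\epsilon_i\mathbb Z^2$ we attach the corresponding copy of $X$ if the edge was replaced by a gate, and of $X_0$ otherwise. The union of these sets is closed. It misses $K_i$, because $X_0$ is at distance at least $\frac14$ from all edges of $\mathbb Z^2$ other than $e$. Moreover, $\R^2\setminus K_i$ is connected, since every gate can be crossed. Let $\Omega_i$ be the unbounded component of $\{\dist(\cdot,K_i)>\eta\}$. For small $\eta>0$, it contains $\Omega_{i-1}$ and all the attached sets, and $|\R^2\setminus\Omega_i|<1/i$. This completes stage $i$.

\textbf{Step 5}: We check that $K:=\R^2\setminus\bigcup_i\Omega_i$ has the stated properties. It is a compact null set in $[-\frac12,\frac12]^2$ with connected complement.

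Let $f\in W^{k,p}(\R^2\setminus K)$. For a square $R$ of the grid $\epsilon_i\mathbb Z^2$, let $P_R$ be the mean of $T_x^{k-1}f$ over the concentric disk of radius $\epsilon_i/8$. If $R$ and $R'$ share an edge, then \eqref{gate} gives
\[
\|P_R-P_{R'}\|_{L^p(R)}\leq C\epsilon_i^k\|\nabla^kf\|_{L^p((R\cup R')\setminus K)},
\]
with $C$ independent of $i$. Take a smooth partition of unity $\{\phi_R\}$ with $\phi_R$ supported in $2R$ and $|\nabla^j\phi_R|\leq C\epsilon_i^{-j}$, and put $f_i:=\sum_R\phi_RP_R$. Writing $f_i=P_R+\sum_{R'}\phi_{R'}(P_{R'}-P_R)$ on $R$, we get
\[
\|f_i\|_{W^{k,p}(R)}\leq C\|f\|_{W^{k,p}(3R\setminus K)}.
\]
If $3R\cap K=\emptyset$, we also get $\|f_i-f\|_{L^p(R)}\leq C\epsilon_i^k\|\nabla^kf\|_{L^p(3R)}$. Thus $(f_i)$ is bounded in $W^{k,p}(\R^2)$ and converges to $f$ in $L^p_{\rm loc}(\R^2\setminus K)$. Passing to a weak limit (weak-$*$ if $p=\infty$) proves $(1)$.

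Define $u:=u_i$ on $\Omega_i$. By \eqref{increment}, $u\in W^{k-1,p}(\R^2\setminus K)$ and $\|\nabla u\|_{L^p(\R^2\setminus K)}\leq\frac18$. Since $u=0$ on $\Omega_0$, also $\|\nabla u\|_{L^1(\R^2\setminus K)}\leq\frac18$. Since $\sum_i\epsilon_i<\frac18$, we have $u=1$ on $[-\frac18,\frac18]^2$. If $u$ were in $W^{1,1}(\R^2)$, integration along horizontal lines would give $\|\nabla u\|_{L^1}\geq\frac12$. This proves $(2)$.
\end{proof}

\begin{cor}\label{initial}
For $n\geq2$, $1<p\leq\infty$ and $1\leq b\leq\infty$, there is a constant sequence of blocks that is bad for the orders $k\leq b$ and good for the orders $k>b$.
\end{cor}

\begin{proof}
For $b=\infty$, take $G:=Q\setminus(\{0\}\times[-\frac12,\frac12]^{n-1})$ and a smooth function on $G$ that jumps across the slit.

For $b<\infty$, let $K$ be given by Proposition \ref{removable} for the order $b+1$, and let $G:=Q\setminus(K\times\R^{n-2})$. The function in $(2)$ shows that $G$ is bad for $k\leq b$.

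Let $u\in W^{b+1,p}(G)$ and $\phi\in C_c^\infty((-1,1)^{n-2})$. By $(1)$ and a cutoff, the functions $\int u(\cdot,t)D^\beta\phi(t)\,dt$ belong to $W^{b+1,p}((-1,1)^2)$. So the derivatives of $u$ in $G$, up to order $b+1$, satisfy the integration by parts formula for all test functions $\psi(x_1,x_2)\phi(t)$ on $Q$. By density they satisfy it for all test functions, and $u\in W^{b+1,p}(Q)$. For $k>b+1$, apply this to the derivatives of $u$. As $|Q\setminus G|=0$, the block is good for all $k>b$.
\end{proof}

\subsection{Gaps that begin at a higher order}

In this subsection $1<p<\infty$. We start with an extension lemma for wedges.

Let $2\leq c\leq n$ and write $x=(y,z)\in\R^c\times\R^{n-c}$. Fix open circular cones $\mathcal C_1,\dots,\mathcal C_M\subset\R^c$ with vertex $0$ and opening angle at most $\pi/4$, whose closures pairwise meet only at $0$. Let $I\subset\R^{n-c}$ be an open cube of side at least one; zero-dimensional factors are to be omitted. For $0<\epsilon<1/4$, put
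\[
A_i:=\{y\in\mathcal C_i:\epsilon<|y|<1\}\times I,\qquad A:=\bigcup_iA_i.
\]
The first factor of $A_i$ is star-shaped with respect to a fixed ball, so the $A_i$ are Lipschitz domains uniformly in $\epsilon$ and $I$. We consider open sets
\begin{equation}\label{shape}
G\subset B^c(0,1)\times I\qquad\text{with}\qquad G\cap\{|y|>\epsilon\}=A.
\end{equation}
The \emph{core} of $G$ is $G^*:=\epsilon^{-1}(G\cap\{|y|<3\epsilon\})$.

\begin{lem}\label{wedge}
Let $c/p\notin\N$ and let $G$ be as in \eqref{shape}. Suppose that, for some $\Lambda$,

$(i)$ every $w\in W^{k,p}(G^*)$ has an extension to $\R^n$ of norm at most $\Lambda\|w\|_{W^{k,p}(G^*)}$;

$(ii)$ every $w\in W^{k,p}(G^*)$ that vanishes on $G^*\cap\epsilon^{-1}A_1$ satisfies
\begin{equation}\label{core}
\|w\|_{W^{k,p}(G^*)}\leq\Lambda\|\nabla^kw\|_{L^p(G^*)}+\Lambda\sum_{\substack{0\leq j\leq k\\ j>k-c/p}}\|\nabla^jw\|_{L^p(G^*\cap\{|y|>1\})}.
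\end{equation}
Then every $u\in W^{k,p}(G)$ has an extension $U$ with
\[
\|U\|_{W^{k,p}(B^c(0,1)\times I)}\leq C\big(\|\nabla^ku\|_{L^p(G)}+\|u\|_{W^{k,p}(A)}\big),
\]
where $C$ depends only on $n,k,p,\Lambda$ and the cones.
\end{lem}

\begin{proof}
Assume that the sum in parentheses is at most one. Let $u_i$ be the Stein extension of $u|_{A_i}$ to $\R^n$, and put $w:=u-u_1$ and $w_i:=u_i-u_1$. Then $w=w_i$ on $A_i$. We claim that
\begin{equation}\label{weighted}
\big\||y|^{j-k}\nabla^jw_i\big\|_{L^p(\{\epsilon<|y|<1\}\times I)}\leq C,\qquad0\leq j\leq k.
\end{equation}
For $j>k-c/p$, this follows from \eqref{hardy1} on the slices where $z$ is constant. Inserting these cases into the rescaled form of \eqref{core}, we get
\begin{equation}\label{corebound}
\sum_{j=0}^k\epsilon^{j-k}\|\nabla^jw\|_{L^p(G\cap\{|y|<3\epsilon\})}\leq C.
\end{equation}
The set $A_i$ occupies a fixed portion of each slice of $B^c(0,3\epsilon)\times I$. So \eqref{corebound} and \eqref{poincare} on the slices give
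\[
\epsilon^{j-k}\|\nabla^jw_i\|_{L^p(B^c(0,3\epsilon)\times I)}\leq C,\qquad0\leq j\leq k.
\]
Now \eqref{weighted} for $j<k-c/p$ follows from \eqref{hardy2}, with $m=k-j$, by downward induction on $j$. As $c/p\notin\N$, this covers all $j$.

Let $W$ be the extension of $w|_{G\cap\{|y|<3\epsilon\}}$ given by $(i)$. By \eqref{corebound}, $\epsilon^{j-k}\|\nabla^jW\|_{L^p(\R^n)}\leq C$ for $0\leq j\leq k$. Let $\eta(y)$ be a standard cutoff that equals $1$ for $|y|\leq\epsilon$ and $0$ for $|y|\geq2\epsilon$. Let $\chi_i(y)$ be smooth and homogeneous of degree zero on $\R^c\setminus\{0\}$, equal to $1$ on $\mathcal C_i$ and to $0$ on the other cones. Then
\[
U:=u_1+\eta W+(1-\eta)\sum_i\chi_iw_i
\]
equals $u$ on $G$. Since $|\nabla^j((1-\eta)\chi_i)|\leq C|y|^{-j}$, the norm estimate follows from \eqref{weighted} and the Leibniz rule.
\end{proof}

As a first application, let $2\leq d\leq n$ with $d/p\notin\N$. Let $H^+$ and $H^-$ be the parts in $B^d(0,1)$ of two opposite cones as above. For $0<\rho<1/4$, we call
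\[
H_\rho:=H^+\cup H^-\cup B^d(0,\rho)
\]
a \emph{hinge}. Let $J\subset\R^{n-d}$ be a cube of side at least one. The core of $H_\rho\times J$ is the product of a fixed Lipschitz domain and a large cube. So $(i)$ holds by Stein's theorem, and $(ii)$ holds by the Poincar\'e inequality on slices. Hence every $u\in W^{k,p}(H_\rho\times J)$ has an extension $U$ with
\begin{equation}\label{hinge}
\|U\|_{W^{k,p}(B^d(0,1)\times J)}\leq C\big(\|\nabla^ku\|_{L^p(H_\rho\times J)}+\|u\|_{W^{k,p}((H^+\cup H^-)\times J)}\big),
\end{equation}
where $C$ is independent of $\rho$ and $J$.

\begin{prop}\label{gap}
Let $2\leq a\leq b\leq\infty$ and $(a-1)p<n$. If $b<\infty$, assume also that $ap<n$. Then there is a sequence of blocks that is bad for the orders $a\leq k\leq b$ and good for all other orders.
\end{prop}

\begin{proof}
Put $c:=\lfloor(a-1)p\rfloor+1$ and $d:=\lfloor ap\rfloor+1$. Since $p>1$,
\begin{equation}\label{cd}
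a-1<\frac cp<a<\frac dp<a+1,\qquad2\leq c\leq n.
\end{equation}
Let $I:=(-1,1)^{n-c}$ and $\epsilon:=1/m$, where $m\geq12$ is an integer. In Steps 1--4 we assume that $b<\infty$, so that $3\leq d\leq n$.

\textbf{Step 1}: We construct the blocks. Let $M:=b-a+2$, and read the indices $i$ modulo $M$. In $\R^d=\R^c\times\R^{d-c}$, consider
\[
Y:=B^c(0,1)\times(0,1)^{d-c},\qquad N_i:=\{y\in\mathcal C_i:1<|y|<3\}\times(0,1)^{d-c}.
\]
Choose distinct $h_1,\dots,h_M\in(-1,1)$, and for each $i$ a set $\Sigma_i$ of $d$ affinely independent points in $Y\cap\{y_1=h_i\}$. Fix $\sigma>0$ so that the closed balls of radius $2\sigma$ about all these points are disjoint and lie in $Y$.

For each $q\in\Sigma_i$, join the rounded end of $q+2\sigma H^-$ to $N_i$, and that of $q+2\sigma H^+$ to $N_{i+1}$, by thin tubes. The tubes run in $Y$, outside the balls and away from $\R^c\times\partial(0,1)^{d-c}$. Since $d\geq3$, they can be taken with disjoint closures. Let $D_i$ be the domain formed by $N_i$ and the tubes and cones attached to it. We choose the tubes so that each $D_i$ is Lipschitz, and so is the union of all the $D_i$ and all the balls $B^d(q,\sigma)$. These choices are now fixed. For $0<\rho<1/4$, set
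\[
D^\rho:=\bigcup_iD_i\ \cup\ \bigcup_i\bigcup_{q\in\Sigma_i}B^d(q,\sigma\rho).
\]
In $B^d(q,\sigma)$, this set coincides with the hinge $q+\sigma H_\rho$.

We repeat this cell periodically along the edge of the wedges:
\[
G:=A\ \cup\bigcup_{\nu\in\{-m,\dots,m-1\}^{d-c}}\epsilon\big(D^\rho+(0,\nu)\big)\times(-1,1)^{n-d}.
\]
Then $G$ satisfies \eqref{shape}. Our block is
\[
G_m:=G\cup\big(Q\cap\{|y|>1/2\}\big),
\]
where $\rho=\rho(m)$ will be chosen in Step 4.

\textbf{Step 2}: For $k\notin[a,b]$, we verify the hypotheses of Lemma \ref{wedge} with $\Lambda$ independent of $m$ and $\rho$.

For $(i)$, use \eqref{hinge} to extend $w$ to all the periodic copies of the cylinders $B^d(q,\sigma)\times(-m,m)^{n-d}$. The union of $G^*$ and these cylinders is uniformly Lipschitz, so Stein's theorem applies to it.

For $(ii)$, it suffices to prove \eqref{core} with $G^*$ replaced by the single cell $D^\rho\times J$, where $J:=(0,1)^{n-d}$, and then to sum the $p$-th powers over the cells. Suppose that there is no uniform constant for the cell. Then there are $\rho_\ell$ and functions $w_\ell$ of norm one in $W^{k,p}(D^{\rho_\ell}\times J)$, vanishing on $N_1\times J$, for which all the norms on the right-hand side of \eqref{core} tend to zero. By Rellich's theorem, a subsequence converges in each $W^{k,p}(D_i\times J)$ to a polynomial $P_i$. We have $P_1=0$, and $\nabla^jP_i=0$ for all integers $j\geq0$ with $j>k-c/p$. By \eqref{hinge},
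\[
1\leq C\|\nabla^kw_\ell\|_{L^p(D^{\rho_\ell}\times J)}+C\sum_i\|w_\ell\|_{W^{k,p}(D_i\times J)},
\]
so some $P_i$ is nonzero.

If $k<a$, then $k-c/p<0$, and this is already a contradiction. Let $k>b$ and put $s:=k-a$, so that $s\geq M-1\geq1$. By \eqref{cd}, $\deg P_i\leq s$.

Fix $q\in\Sigma_i$. The extensions of $w_\ell$ given by \eqref{hinge} are bounded in $W^{k,p}(B^d(q,\sigma)\times J)$. A weak limit of them equals $P_i$ over $q+\sigma H^-$ and $P_{i+1}$ over $q+\sigma H^+$. Since $(a+1)p>d$, its derivatives of order at most $s-1$ are continuous on almost every slice $B^d(q,\sigma)\times\{t\}$. Hence all derivatives of $R_i:=P_{i+1}-P_i$ of order at most $s-1$ vanish on $\Sigma_i\times J$. Those of order $s-1$ are affine functions, so they vanish on the hyperplane $\{y_1=h_i\}$ spanned by $\Sigma_i\times J$. Therefore $\partial_{y_1}^sR_i$ is the only derivative of order $s$ that can be nonzero. Taylor's formula at a point of $\Sigma_i\times J$ gives $R_i=\kappa_i(y_1-h_i)^s$ for some $\kappa_i\in\R$. Summing around the cycle, we obtain
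\begin{equation}\label{cycle}
\sum_{i=1}^M\kappa_i(y_1-h_i)^s\equiv0.
\end{equation}
As $M\leq s+1$, these powers are linearly independent by the Vandermonde determinant. So all $\kappa_i$, and hence all $P_i$, are zero. This contradiction proves $(ii)$.

\textbf{Step 3}: We show that $(G_m)$ is good for $k\notin[a,b]$. Let $u\in W^{k,p}(G_m)$ with $\|\nabla^ku\|_{L^p(G_m)}\leq1$. The set $G':=G_m\cap\{|y|>1/4\}$ is Lipschitz and independent of $m$, and it is connected because $c\geq2$. After subtracting a polynomial of degree less than $k$, we have $\|u\|_{W^{k,p}(G')}\leq C$. The Poincar\'e inequality on the uniformly star-shaped domains $A_i$ then gives $\|u\|_{W^{k,p}(A)}\leq C$.

Let $U$ be the extension of $u|_G$ from Lemma \ref{wedge}, and let $U'$ be the Stein extension of $u|_{G'}$. Fix $\zeta\in C_c^\infty(B^c(0,\frac12))$ with $\zeta=1$ for $|y|\leq\frac14$. Then $\zeta(y)U+(1-\zeta(y))U'$ extends $u$ to $Q$ and has norm at most $C$.

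\textbf{Step 4}: We show that $(G_m)$ is bad for $a\leq k\leq b$. Now $s:=k-a$ satisfies $0\leq s\leq M-2$, so \eqref{cycle} has a nontrivial solution. Define polynomials on $\R^c$ by
\[
P_1:=0,\qquad P_{i+1}:=P_i+\kappa_i(y_1-h_i)^s.
\]
This is consistent modulo $M$, and some $P_{i_0}$ is nonzero.

Define $v$ on $D^\rho$ to be $P_i$ on $D_i$, except in the balls $B^d(q,2\sigma\rho)$. In such a ball, with $q\in\Sigma_i$, put
\[
v:=P_i+\vartheta\,\kappa_i(y_1-h_i)^s.
\]
Here $\vartheta=0$ on $q+\sigma H^-$ and on $B^d(q,\sigma\rho)$. On $q+\sigma H^+$, it is a standard radial cutoff that rises from $0$ to $1$ between the radii $\sigma\rho$ and $2\sigma\rho$. The $W^{k,p}$-norm of $v$ on $D^\rho\cap B^d(q,2\sigma\rho)$ is at most
\[
C\rho^{s-k+d/p}=C\rho^{d/p-a},
\]
which tends to zero with $\rho$, by \eqref{cd}.

Let $u_m:=\zeta(y)\epsilon^sP_i(y/\epsilon)$ on $A_i$. On each copy of the cell, let $u_m$ be the corresponding copy of $\epsilon^sv$, and let $u_m:=0$ for $|y|>1/2$. These definitions agree where they overlap. The polynomials $\epsilon^sP_i(y/\epsilon)$ have bounded coefficients. So we can choose $\rho(m)$ so small that $\|u_m\|_{W^{k,p}(G_m)}\leq C$ for each of the finitely many $k\in[a,b]$.

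Let $U\in W^{k,p}(Q)$ extend $u_m$. For almost every $z\in I$, the function $f(y):=\epsilon^{-s}U(\epsilon y,z)$ on $B^c(0,3)$ vanishes on $\mathcal C_1\cap\{|y|>1\}$ and equals $P_{i_0}$ on $\mathcal C_{i_0}\cap\{|y|>1\}$. By \eqref{poincare}, $\|\nabla^kf\|_{L^p(B^c(0,3))}\geq1/C$. Scaling back and integrating in $z$, we find that
\begin{equation}\label{lower}
\|\nabla^kU\|_{L^p(Q)}\geq\epsilon^{s-k+c/p}/C.
\end{equation}
The exponent equals $c/p-a<0$, so the sequence is bad for $k$.

\textbf{Step 5}: Finally, let $b=\infty$. We take $M=2$ and $G:=A$, and define $G_m$ from $G$ as before. For $k<a$, condition $(i)$ follows from Stein's theorem, and $(ii)$ is trivial because $k-c/p<0$. So Step 3 applies. For $k\geq a$, let $u_m:=\zeta(y)$ on $A_2$ and $u_m:=0$ elsewhere in $G_m$. These functions have bounded norms, and \eqref{lower} holds with $s=0$. Since $c/p-k<0$, the sequence is bad for $k$.
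\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first part follows from Theorem \ref{ascent}. Let $S$ satisfy the assumptions of the second part. If $S=\N$, take a cube. Otherwise, by $(A)$, $S$ has a finite, positive number of gaps.

Consider a gap $[a,b]$ with $a\geq2$. Then $a-1\in S$ and $a\notin S$, so $(A)$ gives $(a-1)p<n$. If $b<\infty$, then also $b+1\in S$. Hence $(B)$, together with the additional assumption for the exceptional exponents, gives $ap<n$. Thus Proposition \ref{gap} applies to this gap. A gap with $a=1$ is covered by Corollary \ref{initial}.

For each gap we now have a sequence of blocks that is bad for the orders in the gap and good for all the others. Lemma \ref{glue} gives a bounded domain with $\Op(\Omega)=S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pairs}]
The positive statement in $(1)$ is $(A)$. If $l<k$, apply the second part of Theorem \ref{main} to $S=\{k,k+1,\dots\}$. If $l>k$ and $kp<n$, apply it to $S=\{1,\dots,k\}$. Both sets satisfy its assumptions, also for the exceptional exponents.

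In $(2)$, necessity follows from $(A)$. Conversely, choose $m$ so that $S$ contains either all integers larger than $m$ or none of them, and take $n>(m+1)p$. Every $k\in S$ with $(k+1)p\geq n$ is then larger than $m$, so $S$ contains all $l>k$. Hence the second part of Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG}
Yu. A. Brudnyi and M. I. Ganzburg,
On an extremal problem for polynomials in $n$ variables,
Math. USSR Izv. 7 (1973), 345--356.

\bibitem{DG}
E. De Giorgi,
Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari,
Mem. Accad. Sci. Torino Cl. Sci. Fis. Mat. Nat. (3) 3 (1957), 25--43.

\bibitem{Gong}
J. Gong,
Sobolev imbeddings and higher-order extensions,
preliminary report on joint work with P. Haj\l asz, P. Koskela and X. Zhong,
Amer. Math. Soc. meeting abstract 1062-28-240 (2010).

\bibitem{HKT}
P. Haj\l asz, P. Koskela and H. Tuominen,
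Sobolev embeddings, extensions and measure density condition,
J. Funct. Anal. 254 (2008), 1217--1234.

\bibitem{Jones}
P. W. Jones,
Quasiconformal mappings and extendability of functions in Sobolev spaces,
Acta Math. 147 (1981), 71--88.

\bibitem{JW}
A. Jonsson and H. Wallin,
Function spaces on subsets of $\R^n$,
Math. Rep. 2 (1984), no. 1.

\bibitem{Koskela}
P. Koskela,
Extensions and imbeddings,
J. Funct. Anal. 159 (1998), 369--384.

\bibitem{KZ}
P. Koskela and Z. Zhu,
Product of extension domains is still an extension domain,
arXiv:1809.07071.

\bibitem{Mazya}
V. Maz'ya,
Sobolev Spaces with Applications to Elliptic Partial Differential Equations,
second edition, Springer, Heidelberg, 2011.

\bibitem{Romanov}
A. S. Romanov,
On the extension of functions that belong to Sobolev spaces,
Siberian Math. J. 34 (1993), 723--726.

\bibitem{Shvar}
P. Shvartsman,
Local approximations and intrinsic characterization of spaces of smooth functions on regular subsets of $\R^n$,
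Math. Nachr. 279 (2006), 1212--1241.

\bibitem{Shvar2}
P. Shvartsman,
On Sobolev extension domains in $\R^n$,
J. Funct. Anal. 258 (2010), 2205--2245.

\bibitem{SZ}
P. Shvartsman and N. Zobin,
On planar Sobolev $L^m_p$-extension domains,
Adv. Math. 287 (2016), 237--346.

\bibitem{Stein}
E. M. Stein,
Singular Integrals and Differentiability Properties of Functions,
Princeton Univ. Press, Princeton, NJ, 1970.

\bibitem{Whitney}
H. Whitney,
Functions differentiable on the boundaries of regions,
Ann. of Math. 35 (1934), 482--485.

\bibitem{Zobin}
N. Zobin,
Whitney's problem on extendability of functions and an intrinsic metric,
Adv. Math. 133 (1998), 96--132.

\end{thebibliography}
\end{document}
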